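# Exact asymptotics for the moderate deviations of the Wiener sausage

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W^a(t)$ be the set swept out up to time $t$ by a ball of radius $a$ whose centre is a standard Brownian motion in $\mathbb R^d$. Van den Berg, Bolthausen and den Hollander found the logarithmic asymptotics of the probability that $|W^a(t)|$ falls below a fixed fraction of its mean. In dimensions two and three we determine this probability up to a factor $1+o(1)$. With $I$ their rate function, we prove that for $d=3$
$$P(|W^a(t)|\le bt)\sim C\,t^{1/3}e^{-I(b)t^{1/3}}\qquad\text{for all }0<b<2\pi a,$$
and that for $d=2$
$$P(|W^a(t)|\le bt/\log t)\sim C\,(\log t)^{1/2}(a^2\log t)^{-\varrho(b)}\,t^{-I(b)}\qquad\text{for all }0<b<2\pi .$$
The exponent $\varrho(b)$ is explicit, and the constants are given by a regularised Fredholm determinant.

We also identify the conditioned path. Up to any time $o(t)$ it is close in total variation to the diffusion predicted by the Swiss cheese picture, with an explicitly distributed random centre. Its occupation measure has Gaussian fluctuations, and the gap between the volume and its upper bound is asymptotically exponential.

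## 1. Introduction and main results: Theorems 1–4

**1.1.** *The Wiener sausage.* Throughout, $d\in\{2,3\}$. Let $\beta$ be Brownian motion in $\mathbb R^d$ with generator $\Delta/2$ and $\beta(0)=0$, and write $P,E$ for its law and expectation. Put
$$W^a(t)=\{x:\ |x-\beta(s)|<a\text{ for some }s\le t\}.$$
The mean volume is asymptotic to $\kappa_at$, with $\kappa_a=2\pi a$, when $d=3$, and to $2\pi t/\log t$ when $d=2$ (Spitzer [22]). The typical fluctuations were found by Le Gall [15]. Volumes far below the mean are governed by the theory of Donsker and Varadhan [10].

**1.2.** *Moderate deviations.* Write $\mathcal E(\psi)=\frac12\|\nabla\psi\|_2^2$ and $F(f)=\int(1-e^{-f})$. For $0<u<1$ let
$$J(u)=\inf\{\mathcal E(\psi):\ \psi\in H^1(\mathbb R^d),\ \|\psi\|_2=1,\ F(\psi^2)\le u\}.\tag{1.1}$$
Van den Berg, Bolthausen and den Hollander [4] proved that
$$\begin{aligned}\log P(|W^a(t)|\le bt)&\sim-I(b)\,t^{1/3},&I(b)&=\kappa_a^{-2/3}J(b/\kappa_a)&&(d=3),\\ \log P(|W^a(t)|\le bt/\log t)&\sim-I(b)\log t,&I(b)&=J(b/2\pi)/2\pi&&(d=2),\end{aligned}\tag{1.2}$$
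and they treated $d\ge4$ as well. Their interpretation is that the rescaled path moves with drift $\nabla\log\phi$, for a minimiser $\phi$ of (1.1), and covers a local fraction $1-e^{-\phi^2}$ of space. This is the *Swiss cheese*. They left the law of the conditioned path open.

Random walk versions of (1.2) are due to Phetpradap [21] and to Liu and Vogel [18]. Asselah and Schapira [1] showed that the conditioned walk folds on the predicted scale. For $d=3$ and almost every $b$, Erhard and Poisat [11] proved that the minimiser is unique and that a skeleton occupation measure of the conditioned walk concentrates near it modulo shifts. They left the law of the shift open. These works estimate the probability of the deviation on the exponential scale only.

**1.3.** *Exact asymptotics.* In the following statements, $\lambda=\lambda(u)>0$ is the Lagrange multiplier of the volume constraint in (1.1), and $C_d(u)\in(0,\infty)$ is the constant (1.5).

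**Theorem 1.** *Let $d=3$, $a>0$ and $u=b/\kappa_a\in(0,1)$. As $t\to\infty$,*
$$P(|W^a(t)|\le bt)\sim C_3(u)\,\kappa_a^{-2/3}\,t^{1/3}\,e^{-I(b)t^{1/3}}.$$

**Theorem 2.** *Let $d=2$, $a>0$ and $u=b/2\pi\in(0,1)$. Put $\varrho(b)=(\lambda u-J(u))/2\pi$. As $t\to\infty$,*
$$P\Big(|W^a(t)|\le\frac{bt}{\log t}\Big)\sim C_2(u)\Big(\frac{\log t}{2\pi}\Big)^{1/2}\Big(\frac{a^2\log t}{2\pi}\Big)^{-\varrho(b)}t^{-I(b)}.$$

Thus the radius, which is absent from the planar rate function, reappears in the prefactor.

Both theorems come from a single statement. Let $G(x)=1/(2\pi|x|)$ for $d=3$ and $G(x)=-\pi^{-1}\log|x|$ for $d=2$. For $\tau>0$ let $\varepsilon$ be the radius at which $G=\tau$, namely $\varepsilon=1/(2\pi\tau)$ or $\varepsilon=e^{-\pi\tau}$. Put $V_\tau=|W^\varepsilon(\tau)|$.

**Theorem 3.** *Let $u\in(0,1)$ and $u_\tau=u+y_\tau/\tau$ with $y_\tau=o(\sqrt\tau)$. As $\tau\to\infty$,*
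$$P(V_\tau\le u_\tau)\sim C_d(u)\,\tau^{(d-1)/2}\,e^{-\tau J(u)+\lambda y_\tau}.$$

**1.4.** *The constant.* We need the following facts about (1.1), which are proved in Section 7. Write $\Phi(r)=r-1+e^{-r}$.

**Proposition 1.** *Let $u\in(0,1)$.*

(i) *Up to shifts, (1.1) has exactly one nonnegative minimiser. Its radial representative $\phi$ is smooth, strictly positive and exponentially decaying, and $\nabla\log\phi$ is bounded together with all its derivatives. With $\rho=\phi^2$ we have $F(\rho)=u$ and*
$$-\tfrac12\Delta\phi+\lambda e^{-\rho}\phi=\mu\phi,\qquad 0<\mu<\lambda,\qquad \mu=J(u)+\lambda\!\int\!\rho e^{-\rho}.\tag{1.3}$$

(ii) *Suppose that finitely or countably many nonzero functions $\psi_i\ge0$ satisfy $\sum\|\psi_i\|_2^2\le1$, $\sum\mathcal E(\psi_i)\le J(u)$ and $\sum\int\Phi(\psi_i^2)\ge1-u$. Then there is only one of them, and it is a shift of $\phi$.*

(iii) *Put $U=\lambda e^{-\rho}-\mu$, $\mathsf H=-\frac12\Delta+U$ and $\mathsf L=\mathsf H-2\lambda\rho e^{-\rho}$. If $\psi\in H^1$ is orthogonal to $\phi$ and $\phi e^{-\rho}$, then $\langle\psi,\mathsf L\psi\rangle\ge0$. Equality holds exactly on the span of $\partial_1\phi,\dots,\partial_d\phi$.*

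Since $U(\infty)>0$, the operator $\mathsf H\ge0$ has $0$ as a simple isolated eigenvalue. Let $\mathsf G$ be its inverse on $\phi^\perp$, extended by $\mathsf G\phi=0$. Define
$$\gamma(x)=\lim_{y\to x}[\mathsf G(y,x)-G(y-x)],\qquad \mathsf V(f)=2\langle\phi f,\mathsf G\phi f\rangle,\qquad \mathsf K=\mathsf G^{1/2}\,2\lambda\rho e^{-\rho}\,\mathsf G^{1/2}.\tag{1.4}$$
The function $\gamma$ is well defined and bounded (see Section 5.1). The operator $\mathsf K$ is Hilbert–Schmidt, because $\mathsf G\le C(1-\Delta)^{-1}$ and the convolution kernel of $(1-\Delta)^{-1}$ is square integrable for $d\le3$.

Let $\mathbf n$ be the unit vector in the direction of $\mathsf G^{1/2}(\phi e^{-\rho})$. Let $\varkappa_1\ge\varkappa_2\ge\cdots$ be the eigenvalues of the compression of $\mathsf K$ to $\{\phi,\mathbf n\}^\perp$. Proposition 1(iii) says that $\varkappa_1=\dots=\varkappa_d=1>\varkappa_{d+1}$, the first $d$ eigenvectors being $\mathsf H^{1/2}\partial_i\phi$. The constant is
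$$C_d(u)=\frac{(\int\phi)^2}{\lambda\sqrt{2\pi\mathsf V(e^{-\rho})}}\left(\frac{\langle\partial_1\phi,\mathsf H\partial_1\phi\rangle}{\pi e}\right)^{d/2}\frac{\exp\big[\lambda\int\gamma\rho e^{-\rho}-\frac12\langle\mathbf n,\mathsf K\mathbf n\rangle\big]}{\prod_{i>d}\big[(1-\varkappa_i)e^{\varkappa_i}\big]^{1/2}}.\tag{1.5}$$

**1.5.** *The conditioned path.* Let $X$ be the diffusion with generator $\mathcal L=\frac12\Delta+\nabla\log\phi\cdot\nabla$. Let $P^\phi$ be the law of $X-X_0$ when $X_0$ has density $\phi/\int\phi$. Define the centre $z_\tau$ of the Brownian path by $\int_0^\tau\tanh(\beta_i(s)-z_{\tau,i})\,ds=0$ for $1\le i\le d$.

**Theorem 4.** *Let $u\in(0,1)$ and $P_\tau=P(\,\cdot\mid V_\tau\le u)$. The following hold as $\tau\to\infty$.*

(i) *If $T=o(\tau)$, then the total variation distance between $P_\tau$ and $P^\phi$ on the time interval $[0,T]$ tends to zero.*

(ii) *Let $\alpha<1$. If events $\mathcal A_\tau$ are determined by the path on $[0,\alpha\tau]$ and $P^\phi(\mathcal A_\tau)\to0$, then $P_\tau(\mathcal A_\tau)\to0$.*

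(iii) *Under $P_\tau$, the law of $\beta(\tau)$ converges to the law with density $(\phi*\phi)/(\int\phi)^2$. The law of $\tau(u-V_\tau)$ converges to the exponential law with rate $\lambda$.*

(iv) *For $f\in C_c^\infty(\mathbb R^d)$, the law under $P_\tau$ of $\tau^{-1/2}\int_0^\tau[f(\beta(s)-z_\tau)-\langle\rho,f\rangle]\,ds$ converges to the centred Gaussian law with variance*
$$2\sup\big\{2\langle\phi f,\psi\rangle-\langle\psi,\mathsf L\psi\rangle:\ \psi\in H^1,\ \psi\perp\phi,\ \phi e^{-\rho},\ \phi\tanh x_1,\dots,\phi\tanh x_d\big\}.$$

**1.6.** *Comments.*

I. Each of the $d$ shifts of the minimiser contributes a factor $\tau^{1/2}$ in Theorem 3. The constraint contributes $\tau^{-1/2}$, as in the theorem of Bahadur and Ranga Rao [2].

II. Laplace approximations for smooth functionals of an empirical measure go back to Bolthausen [6], Kusuoka and Tamura [14], and Bolthausen, Deuschel and Tamura [7]. The volume $V_\tau$ is not such a functional, and we need it to precision $o(1/\tau)$. The main work is an expansion of $V_\tau$ whose remainders have exponential moments, even after conditioning on an event of probability $\tau^{-1/2}$.

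III. Our corrector is modelled on those used for domains with many small holes [20], [12]. Stochastic calculus was applied to sausage fluctuations in [9]. We remove the shifts by the Faddeev–Popov device. A limit law of the form $P^\phi$ was obtained for the mean-field polaron in [8]. For $d=3$, the scaling and the determinant resemble those of Bogoliubov theory in the Gross–Pitaevskii limit [5].

IV. We do not treat $d\ge4$. There $\mathsf K$ is not Hilbert–Schmidt and (1.5) has no meaning, so we expect further terms in the exponent.

## 2. Proof of Theorems 1–4

Fix $u$ and write $J=J(u)$. Positive constants $c,C$ depend only on $d$ and $u$, and further dependence is shown by a subscript. All estimates are for $\tau$ large.

**2.1.** *Scaling.* If $t=(a/\varepsilon)^2\tau$, then $|W^a(t)|$ has the law of $(a/\varepsilon)^dV_\tau$.

For $d=3$ we have $\tau=(t/\kappa_a^2)^{1/3}$ and $(a/\varepsilon)^3=\kappa_at$. So Theorem 1 is Theorem 3 with $y_\tau=0$.

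For $d=2$ we have $(a/\varepsilon)^2=t/\tau$, and we take $u_\tau=b\tau/\log t$. Then
$$2\pi\tau=\log t-\log\frac{a^2\log t}{2\pi}+o(1),\qquad y_\tau=-\frac u{2\pi}\log\frac{a^2\log t}{2\pi}+o(1),$$
so Theorem 2 also follows from Theorem 3.

**2.2.** *Change of measure: Propositions 2–4.* Let $L_\tau$ be the normalised occupation measure of the path on $[0,\tau]$.

**Proposition 2.** *For every weak neighbourhood $O$ of $\rho\,dx$,*
$$\limsup_{\tau\to\infty}\tau^{-1}\log P(V_\tau\le u_\tau,\ \text{no shift of }L_\tau\text{ lies in }O)<-J.$$

Let $Q$ be the stationary law of $X$. It is reversible, with invariant density $\rho$. We regard $V_\tau$ and $L_\tau$ also as functionals of $X$. Let $h_i(x)$ be the multiple of $\tanh x_i$ for which $\langle\rho,\partial_ih_i\rangle=1$. Put $f_0=e^{-\rho}-\langle\rho,e^{-\rho}\rangle$ and
$$\xi=\sqrt\tau(L_\tau-\rho),\qquad \Lambda=\int_0^\tau f_0(X_s)\,ds,\qquad \Theta=\langle\xi,h\rangle,\qquad R=\tau(V_\tau-u)-\Lambda .$$
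Then $S=(\xi,\Lambda/\sqrt\tau,\Theta)$ takes values in the Hilbert space $\mathcal H=H^{-2}(\mathbb R^d)\oplus\mathbb R\oplus\mathbb R^d$. It has the form $\tau^{-1/2}\int_0^\tau\mathbf f(X_s)ds$, where $\mathbf f:\mathbb R^d\to\mathcal H$ is bounded, continuous and centred under $\rho$.

By Girsanov's formula and (1.3), every path functional $\Psi\ge0$ satisfies
$$\int E\,\Psi(\beta-z)\,dz=e^{-\tau J}E_Q\Big[\frac{e^{\lambda\Lambda}\,\Psi(X)}{\phi(X_0)\phi(X_\tau)}\Big].\tag{2.1}$$
Fix $A$ such that $P(\sup_{s\le\tau}|\beta(s)|>A\tau/3)\le e^{-(J+1)\tau}$. For $\delta>0$ define
$$w=\frac{1\{|X_0|\vee|X_\tau|\le A\tau\}}{\phi(X_0)\phi(X_\tau)},\qquad \mathcal G=\{\|S\|\le\delta\sqrt\tau,\ w>0\},$$
$$Y=w\,1_{\mathcal G}\,e^{\lambda(\Lambda-y_\tau)-|\Theta|^2/2}\,1\{\Lambda+R\le y_\tau\}.$$
For $j\in\mathbb Z$ let $\nu_j$ be the measure $\sqrt\tau\,Q$ restricted to $\{j\le\Lambda-y_\tau<j+1\}$.

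**Proposition 3.** *There are $\delta>0$ and $p>1$ such that $\int Y^p\,d\nu_j\le Ce^{-c|j|}$ for all $j$.*

To describe the limit, let $Z$ be white noise on $\mathbb R^d$ and put
$$\xi_\infty=\sqrt2\,\phi\,\mathsf G^{1/2}Z,\qquad\Theta_\infty=\langle\xi_\infty,h\rangle,\qquad S_\infty=(\xi_\infty,\langle\xi_\infty,f_0\rangle,\Theta_\infty).$$
Let $P_0$ be the law of $Z$ conditioned on $\langle Z,\mathbf n\rangle=0$, that is, on $\langle\xi_\infty,f_0\rangle=0$. Let $Z_i$ be the coordinate of $Z$ along the unit eigenvector belonging to $\varkappa_i$. Define $R_\infty$ by
$$-\lambda R_\infty=\lambda\int\gamma\rho e^{-\rho}-\tfrac12\langle\mathbf n,\mathsf K\mathbf n\rangle+\tfrac12\sum_i\varkappa_i(Z_i^2-1).\tag{2.2}$$

**Proposition 4.** *Let $T=o(\tau)$. Let $\Psi_\tau\in[0,1]$ be determined by $X$ on $[0,T]$, with $E_Q\Psi_\tau\to\bar\Psi$. Let $f_1\ge0$ be bounded and measurable. For each $j$, the image of $\Psi_\tau f_1(X_\tau)\,\nu_j$ under $(\Lambda-y_\tau,S,R)$ converges weakly to*
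$$\frac{\bar\Psi\,\langle\rho,f_1\rangle}{\sqrt{2\pi\mathsf V(f_0)}}\ \mathrm{Leb}|_{[j,j+1)}\otimes P_0\big((S_\infty,R_\infty)\in\cdot\big).$$

**2.3.** *Proof of Theorems 3 and 4.*

1. We first remove the shift. Take $\delta$ from Proposition 3 and put
$$\bar h(z)=\langle L_\tau,h(\cdot-z)\rangle,\qquad \mathcal D=\Big(\frac\tau{2\pi}\Big)^{d/2}\int1_{\mathcal G}(\beta-z)\,e^{-\tau|\bar h(z)|^2/2}\,dz .$$
The integral extends over $|z|\le A\tau$ at most, so $\mathcal D\le C\tau^{3d/2}$.

Consider a sequence of paths with $\tau\to\infty$, $\sup|\beta|\le A\tau/3$, and $L_\tau(x_\tau+\cdot)\to\rho$ weakly for some $x_\tau$. The coordinate $\bar h_i$ is a decreasing function of $z_i$ alone. Moreover, $\bar h(x_\tau+\cdot)$ converges locally in $C^1$ to a function that has value $0$ and derivative $-\mathrm{Id}$ at the origin. On a small fixed neighbourhood of $x_\tau$ the indicator is eventually $1$, and outside it $|\bar h|$ is bounded below. Hence $\mathcal D\to1$ along the sequence.

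Together with Proposition 2, this gives for each $\eta>0$
$$E\big[|\mathcal D-1|;V_\tau\le u_\tau\big]\le\eta\,P(V_\tau\le u_\tau)+e^{-(J+c_\eta)\tau}.\tag{2.3}$$

2. By (2.1),
$$E[\mathcal D;V_\tau\le u_\tau]=(2\pi)^{-d/2}\tau^{(d-1)/2}e^{-\tau J+\lambda y_\tau}\sum_j\int Y\,d\nu_j .\tag{2.4}$$
Proposition 3 allows us to pass to the limit term by term, and it gives uniform integrability in each term. Proposition 4 shows that $X_0$, $X_\tau$ and $S$ are tight under $\nu_j$. We may therefore truncate the two factors $1/\phi$ and apply Proposition 4. The discontinuity set of the indicator in $Y$ has limiting measure zero. Since $\langle\rho,1/\phi\rangle=\int\phi$, integration over the first coordinate yields
$$\sum_j\int Y\,d\nu_j\ \longrightarrow\ \frac{(\int\phi)^2}{\lambda\sqrt{2\pi\mathsf V(f_0)}}\ E_0\big[e^{-\lambda R_\infty-|\Theta_\infty|^2/2}\big].\tag{2.5}$$

3. Put $n_0^2=\langle\partial_1\phi,\mathsf H\partial_1\phi\rangle$. For $i\le d$, the coordinate $Z_i$ contributes $Z_i\,\partial_i\rho/(\sqrt2n_0)$ to $\xi_\infty$. It therefore contributes $-Z_i/(\sqrt2n_0)$ to the $i$th component of $\Theta_\infty$, and nothing to the other components. Since $\varkappa_i=1$, integration over $Z_i$ gives $\sqrt2\,n_0e^{-1/2}$, whatever the values of the remaining coordinates.

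Each $Z_i$ with $i>d$ then gives $[(1-\varkappa_i)e^{\varkappa_i}]^{-1/2}$. Hence the right-hand side of (2.5) equals $(2\pi)^{d/2}C_d(u)$. Theorem 3 now follows from (2.3) and (2.4).

4. Take $y_\tau=0$. By (2.3) and (2.1), $P_\tau$ is within $o(1)$ in total variation of the law of $X-X_0$ under $YQ/E_QY$.

Repeat Step 2 with an extra bounded factor. Allowing an arbitrary sequence of indicators of events on $[0,T]$, and passing to subsequences, gives (i).

In the same way, $X_0$, $X_\tau$ and $-\Lambda-R=\tau(u-V_\tau)$ are asymptotically independent. Their limiting densities are $\phi/\int\phi$, $\phi/\int\phi$ and $\lambda e^{-\lambda x}1\{x>0\}$. This gives (iii).

In (ii) we have $Q(X-X_0\in\mathcal A_\tau)\to0$, because $\rho\le C\phi$. By Lemma 3(a) below, the same holds under each $\nu_j$. Proposition 3 then gives the claim.

5. The limit law of $S$ under $YQ/E_QY$ is obtained by tilting $P_0$ with the integrand in (2.5). By Step 3, the $Z_i$ with $i>d$ become independent centred Gaussians with variances $(1-\varkappa_i)^{-1}$.

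The centre of $X$ is the zero of $\bar h$, which is $(\Theta+o(1))/\sqrt\tau$. So the variable in (iv) equals $\langle\xi+\Theta\cdot\nabla\rho,f\rangle+o(1)$. The map $\xi\mapsto\xi+\langle\xi,h\rangle\cdot\nabla\rho$ is the projection onto $\{\langle\xi,h\rangle=0\}$ along the first $d$ modes. Write $\xi=2\phi\psi$. Then $\frac12\sum(1-\varkappa_i)Z_i^2$ is the quadratic form $\langle\psi,\mathsf L\psi\rangle$, which this projection leaves unchanged. The variance formula in (iv) follows. ∎

## 3. Localisation: proof of Proposition 2

Let $p_v$ be the Brownian heat kernel. In this section $\ell_s=\tau^{-1}\int_0^sk_r\,dr$, where $k_r=p_\sigma(\beta(r)-\cdot)$. Write $T_x$ for the first time at which the path is within distance $\varepsilon$ of $x$.

**Lemma 1.** *For $\sigma,\eta\in(0,1)$ and $\tau\ge\tau_0(\sigma,\eta)$,*
$$P\big(F(\ell_\tau)>V_\tau+\eta\big)\le e^{-c\eta^2\tau/\sigma}.$$

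*Proof.* 1. Let $g=\int_0^\sigma p_v\,dv$, and let $\tau'=\tau+O_\sigma(1)$ be its value at radius $\varepsilon$. The process
$$\Xi_s(x)=1\{T_x>s\}\big(1-g(\beta(s)-x)/\tau'\big)-e^{-\ell_s(x)}$$
is continuous in $s$ and bounded by $1$ in absolute value. It satisfies $\|\Xi_0\|_1=o(1)$ and $\int\Xi_\tau=F(\ell_\tau)-V_\tau+o(1)$.

Away from the origin, $\frac12\Delta g=p_\sigma$. Itô's formula therefore gives
$$d\Xi_s=-\tau^{-1}k_s\Xi_s\,ds-\frac{1\{T_x>s\}}{\tau'}\nabla g(\beta(s)-x)\cdot d\beta(s)+O_\sigma(\tau^{-2})\,ds,$$
where the error is measured in $L^1(dx)$.

2. Put $\bar\Xi_s=\Xi_s*p_{\sigma'}$, with $\sigma'$ so small that
$$\|(k_s\Xi_s)*p_{\sigma'}-k_s\bar\Xi_s\|_1\le\int p_{\sigma'}(z)\,\|p_\sigma(\cdot-z)-p_\sigma\|_1\,dz\le\eta/4 .$$
Choose a convex $\Upsilon\in C^2(\mathbb R)$ with $\Upsilon(0)=0$, with $\Upsilon'=0$ on $(-\infty,-\eta/4]$, and with $\Upsilon'=1$ on $[0,\infty)$. Then $\Upsilon(r)\ge r$ and $r\Upsilon'(r)\ge-\eta/4$.

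Apply Itô's formula to $\int\Upsilon(\bar\Xi_s)\,dx$. Its drift is at most $\eta/(2\tau)+O_{\sigma,\eta}(\tau^{-2})$. Its martingale part has total bracket at most $\tau\|\nabla g\|_1^2/\tau'^2\le C\sigma/\tau$. Since $\int\Xi_\tau\le\int\Upsilon(\bar\Xi_\tau)$, the exponential martingale inequality proves the lemma. ∎

*Proof of Proposition 2.* 1. Mukherjee and Varadhan [19, Theorems 3.2 and 4.1] embed the probability measures modulo shifts in a compact metric space $\mathcal X$. Its points are the empty, finite or countable families $\alpha=\{\alpha_i\}$ of measures modulo shifts with total mass at most $1$. Convergence means convergence of $\sum_i\int f\,d\alpha_i^{\otimes n}$ for every $n\ge2$ and every continuous shift-invariant $f$ that vanishes as the diameter of its arguments tends to infinity.

They prove that $L_\tau$ satisfies the large deviation principle in $\mathcal X$, with speed $\tau$ and lower semicontinuous rate function $\mathcal I(\alpha)=\sum_i\mathcal E(\sqrt{d\alpha_i/dx})$.

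If probability measures converge in $\mathcal X$ to $\{\rho\}$, then the case $n=2$ shows that they are tight modulo shifts. Suitable shifts therefore converge weakly to $\rho$. So it suffices to bound $P(V_\tau\le u_\tau,\,L_\tau\in\mathcal C)$ for a closed set $\mathcal C\subset\mathcal X$ that does not contain $\{\rho\}$.

2. Put $F_\sigma(\alpha)=1-\sum_i\int\Phi(\alpha_i*p_\sigma)$, so that $F_\sigma(L_\tau)=F(\ell_\tau)$. Expanding $\Phi$ in its power series shows that $F_\sigma$ is continuous on $\mathcal X$. If $\mathcal I(\alpha)\le J$, then
$$|F_\sigma(\alpha)-F_0(\alpha)|\le\sum_i\|\alpha_i*p_\sigma-\alpha_i\|_1\le C\sqrt\sigma .$$
Hence $F_0$ is continuous on the compact set $\mathcal C\cap\{\mathcal I\le J\}$. By Proposition 1(ii), it exceeds $u$ there.

For small $\sigma$, the infimum of $\mathcal I$ over $\mathcal C\cap\{F_\sigma\le u+2\sigma^{1/4}\}$ is therefore strictly larger than $J$. Combine the large deviation upper bound with Lemma 1 for $\eta=\sigma^{1/4}$. The rate $c\sigma^{-1/2}$ in that lemma also exceeds $J$ for small $\sigma$. ∎

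## 4. Additive functionals of the diffusion

Let $Q_t=e^{t\mathcal L}$, and let $\Pi$ be the projection onto the constants in $L^2(\rho)$. Multiplication by $\phi$ conjugates $-\mathcal L$ to $\mathsf H$, so $\|Q_t-\Pi\|\le e^{-ct}$. From now on $\nu$ denotes any one of the measures $\nu_j$. All bounds are uniform in $j$.

**4.1.** *Concentration.* The first lemma is a Hilbert space form of an inequality of Lezaud [17].

**Lemma 2.** *Let $f$ take values in a separable Hilbert space, with $\int f\rho=0$, $\sup\|f\|\le b$ and $\int\|f\|^2\rho\le\alpha$. Then*
$$Q\Big(\Big\|\int_0^Tf(X_s)\,ds\Big\|>z\Big)\le4\exp\Big[-\frac{cz^2}{T\alpha+bz}\Big].$$

*Proof.* Call the integral $\mathbf I$. Write $\|\mathbf I\|^{2n}$ as an integral of a product of $n$ inner products, and fix one of the $(2n)!$ orders of the times. Read in this order, the product is a composition of $2n$ maps between tensor powers of the Hilbert space. Each map either tensors with $f(X_s)$ or contracts one factor against $f(X_s)$.

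As a multiplication operator between Hilbert-valued $L^2(\rho)$ spaces, each such map $\mathsf A$ satisfies
$$\|\mathsf A\|\le b,\qquad \|\mathsf A\Pi\|\le\sqrt\alpha,\qquad \|\Pi\mathsf A\|\le\sqrt\alpha,\qquad\Pi\mathsf A\Pi=0.$$
In the expectation, write each intervening semigroup as $\Pi+(Q_t-\Pi)$. This gives at most $4^n$ terms.

In a nonzero term, the factors $\Pi$ cut the maps into $i\le n$ blocks of length at least two. Integrating over the first time of each block gives at most $T^i/i!$. Every other time gives a constant. Hence
$$\frac{E_Q\|\mathbf I\|^{2n}}{(2n)!}\le C^n\sum_{i=1}^n\frac{(T\alpha)^i\,b^{2n-2i}}{i!}.$$
It follows that $E_Q\cosh(\theta\|\mathbf I\|)\le2e^{C\theta^2T\alpha}$ for $0\le\theta\le c/b$. Now optimise Markov's inequality. ∎

**4.2.** *Local bounds.* We use the spectral method of Nagaev and Guivarc'h (see [13]). By interpolation, $Q_t$ has a spectral gap on $L^4(\rho)$ as well. For complex $f$ with $\langle\rho,f\rangle=0$ and $\|f\|_\infty\le c$, perturbation of a simple isolated eigenvalue gives
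$$e^{t(\mathcal L+f)}=e^{t\,\mathsf e(f)}\,\psi_f\otimes\psi_f+O(e^{-ct}),\qquad \mathsf e(f)=\tfrac12\mathsf V(f)+O(\|f\|_\infty^3).\tag{4.1}$$
Here the first error is in the operator norm of $L^2(\rho)$, the form $\mathsf V$ is extended bilinearly, and $\|\psi_f-1\|_{L^4(\rho)}\le C\|f\|_\infty$.

**Lemma 3.** (a) *Let $0<T\le\tau$. If $\mathcal A$ is determined by $X$ on $[0,\tau-T]$, or by $X$ on $[T,\tau]$, then*
$$\nu(\mathcal A)\le C(\tau/T)^{1/2}Q(\mathcal A)^{1/2}.$$
*In particular, $\nu$ has total mass at most $C$.*

(b) *There is $r>1$ such that, for real $f$ with $\langle\rho,f\rangle=0$ and $\|f\|_\infty\le c$,*
$$\int w^r\exp\Big[\int_0^\tau f(X_s)ds\Big]d\nu\le C\exp\big[\tfrac12\tau\mathsf V(f)+C\tau\|f\|_\infty^3\big].$$

*Proof.* Bound the indicator of the unit interval by a nonnegative integrable function whose Fourier transform is supported in a small interval $[-\theta_0,\theta_0]$.

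(a) Reversing time if necessary, the Markov property and (4.1) give
$$|E_Q[1_{\mathcal A}e^{i\theta\Lambda}]|\le CQ(\mathcal A)^{1/2}e^{-c\theta^2T}\qquad(|\theta|\le\theta_0).$$
Integrate over $\theta$.

(b) Apply (4.1) to $f+i\theta f_0$, with the function $\phi^{-r}1\{|\cdot|\le A\tau\}$ at both ends. For $r<3/2$ this function is bounded in $L^{4/3}(\rho)$. The leading term is therefore at most
$$C\exp[\tfrac12\tau\mathsf V(f)+C\tau\|f\|^3_\infty-c\theta^2\tau].$$
The squared $L^2(\rho)$ norm of the same function is at most $C\tau^de^{C(r-1)\tau}$. So the error term is exponentially small when $r$ is close to $1$. Integrate over $\theta$. ∎

Define the trace class operator $\Sigma$ on $\mathcal H$ by $\langle x,\Sigma x\rangle=\mathsf V(\langle x,\mathbf f\rangle)$. It is the covariance of $S_\infty$ before conditioning. Let $\Pi_n$ project onto its first $n$ eigenvectors.

Since $\mathsf V$ vanishes only on constants, $\alpha_n=\int\|(1-\Pi_n)\mathbf f\|^2\rho$ tends to zero. Applying Lemmas 2 and 3(a) to each half of $[0,\tau]$ gives
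$$\nu\big(\|(1-\Pi_n)S\|>z\big)\le C\exp\Big[-\frac{cz^2}{\alpha_n+z/\sqrt\tau}\Big].\tag{4.2}$$

**4.3.** *A local limit theorem.*

**Lemma 4.** *Proposition 4 holds with the coordinate $R$ omitted.*

*Proof.* 1. We show that $\|e^{\mathcal L+i\theta f_0}\|<1$ for $\theta\ne0$. Under a bridge, the support of the law of $\int_0^1f_0(X_s)ds$ is a nondegenerate interval. So the modulus of the kernel of $e^{\mathcal L+i\theta f_0}$ is strictly smaller than the kernel of $Q_1$. This modulus defines a symmetric operator $\mathsf T$ on $L^2(\rho)$.

Suppose that $\|\mathsf T\|=1$. Then there are unit vectors $\psi_n\ge0$ with $\langle\psi_n,\mathsf T\psi_n\rangle_\rho\to1$. The spectral gap of $Q_1$ forces $\psi_n\to1$. Hence $\langle1,\mathsf T1\rangle_\rho=1$, a contradiction.

2. Let $f=\langle x,\mathbf f\rangle$ with $x\in\mathcal H$. Let $k\in L^1(\mathbb R)$ be continuous, with compactly supported Fourier transform. Apply Fourier inversion to
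$$\sqrt\tau\,E_Q\big[\Psi_\tau f_1(X_\tau)\,k(\Lambda-y_\tau)\,e^{i\langle x,S\rangle}\big],$$
and use the Markov property at time $T$.

By Step 1 and continuity in the potential, the frequencies $|\theta|\ge\theta_0$ contribute $o(1)$. For $|\theta|<\theta_0$, (4.1) bounds the integrand by $C_x\sqrt\tau e^{-c\theta^2\tau}$. Replace $\theta$ by $\theta/\sqrt\tau$. The phase accumulated on $[0,T]$ then tends to zero in probability, and $y_\tau/\sqrt\tau\to0$. By dominated convergence the limit is
$$\bar\Psi\langle\rho,f_1\rangle\int k\,\int_{\mathbb R}e^{-\mathsf V(\theta f_0+f)/2}\frac{d\theta}{2\pi}=\frac{\bar\Psi\langle\rho,f_1\rangle\int k}{\sqrt{2\pi\mathsf V(f_0)}}\,E_0e^{i\langle x,S_\infty\rangle}.$$

3. Take $k$ to be a fixed strictly positive function of this kind, multiplied by an arbitrary character of $\mathbb R$. Lévy's continuity theorem gives the convergence of the finite-dimensional marginals, weighted by the fixed function. We may divide by that function on $[j,j+1)$. Estimate (4.2) upgrades the result to convergence in $\mathbb R\times\mathcal H$. ∎

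## 5. Expansion of the volume

Fix $\sigma\in(0,1)$. From now on $\tau\ge\tau_0(\sigma)$, and $o(1)$ refers to $\tau\to\infty$ at fixed $\sigma$. Constants without a subscript do not depend on $\sigma$.

**5.1.** *The corrector.* The transition density of $X$ is
$$q_v(y,x)=\frac{\phi(x)}{\phi(y)}\,p_v(x-y)\,a_v(y,x),$$
where $a_v$ is the Brownian bridge expectation of $\exp[-\int_0^vU]$. For $v\le1$, the function $a_v-1$ and all its spatial derivatives are $O(v)$. Hence, for $v\le 1$ and for derivatives $\partial^n$ of order $n\le4$ in $(x,y)$,
$$|\partial^nq_v(y,x)|\le Cv^{-n/2}p_{2v}(x-y),\qquad q_v(y,x)\ge cv^{-d/2}\ \text{ if }|x-y|\le\sqrt v.\tag{5.1}$$
Also $q_v\le C$ for $v\ge1$.

Put
$$k=q_\sigma,\qquad g=\int_0^\sigma q_v\,dv,\qquad g_*=\int_0^\sigma p_{2v}\,dv,\qquad \Gamma(z)=|z|^{1-d}e^{-|z|/\sqrt\sigma}.$$
The operators $\nabla$ and $\mathcal L$ act on the first variable $y$ of a kernel. Off the diagonal we have $\mathcal Lg=k$, $g\le Cg_*(x-y)$ and $|\nabla g|\le C\Gamma(x-y)$.

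As $y\to x$, uniformly in $x$,
$$g(y,x)=\frac{\phi(x)}{\phi(y)}\big[G(y-x)+\gamma_\sigma(x)+o(1)\big].\tag{5.2}$$
Here $\gamma_\sigma(x)$ is a constant plus $\int_0^\sigma p_v(0)(a_v(x,x)-1)\,dv$, so it is bounded and Lipschitz. Since $\mathsf G=\int_0^\infty(e^{-v\mathsf H}-\phi\otimes\phi)\,dv$, we obtain
$$\gamma(x)=\gamma_\sigma(x)-\sigma\rho(x)+\int_\sigma^\infty\big(q_v(x,x)-\rho(x)\big)\,dv .\tag{5.3}$$

We now adjust $g$ so that it is nearly constant on the sphere $|y-x|=\varepsilon$. Fix $\chi\in C_c^\infty$ equal to $1$ near the origin, and set
$$\vartheta(y,x)=\tau\varepsilon^d\,\frac{\nabla\log\phi(x)\cdot(y-x)}{|y-x|^d}\,\chi(y-x),\qquad \tilde g=\Big(1-\frac{\gamma_\sigma(x)}\tau\Big)g+\vartheta .$$
By (5.2), uniformly in $x$,
$$\tilde g(y,x)=\tau+o(1)\qquad\text{when }|y-x|=\varepsilon.\tag{5.4}$$

Without the cutoff, $\vartheta$ is harmonic in $y$. Hence $|\nabla\vartheta|+|\mathcal L\vartheta|\le C\tau\varepsilon^d|y-x|^{-d}$. Put
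$$m=(g-\gamma_\sigma(x))k,\qquad\tilde m=(\tilde g-\gamma_\sigma(x))k+\tau\mathcal L\vartheta.$$
On the region $|y-x|\ge\varepsilon$ we then have
$$|\tilde g|\le Cg_*,\qquad|\nabla\tilde g-\nabla g|\le\frac{C_\sigma}\tau\Gamma,\qquad\|\tilde m-m\|_1\le C_\sigma\frac{\log\tau}\tau,\qquad\|\tilde m-m\|_{6/5}\le C_\sigma .\tag{5.5}$$
The norms are taken in $x$ over this region, uniformly in $y$.

**5.2.** *The identity.* Let $B$ be the Brownian motion driving $X$, and let $T_x$ now refer to $X$. Define
$$\ell_s(x)=\frac1\tau\int_0^sk(X_r,x)\,dr,\qquad \zeta_s(x)=1\{T_x>s\}\,e^{\ell_s(x)}-1 .$$
Write $\ell=\ell_\tau$ and $\xi_\sigma=\xi Q_\sigma=\sqrt\tau(\ell-\rho)$. By (5.1), the map $\xi\mapsto\xi_\sigma$ is bounded from $H^{-2}$ to $H^2\subset L^\infty$.

The events $\mathcal K_s=\{\sup_x\ell_s(x)\le\|\rho\|_\infty+1\}$ decrease in $s$, and $|\zeta_s|\le C$ on $\mathcal K_s$. Put
$$N_s=\int_0^s1_{\mathcal K_r}(1+\zeta_r)\,\nabla\tilde g(X_r,\cdot)\cdot dB_r,\qquad \mathcal B_s=\frac1\tau\int_0^s(1+\zeta_r)\,m(X_r,\cdot)\,dr,$$
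$$D_s=1_{\mathcal K_s}\big\langle e^{-\rho},(1+\zeta_s)\nabla\tilde g(X_s,\cdot)-\nabla g(X_s,\cdot)\big\rangle,\qquad M=\int_0^\tau D_s\cdot dB_s .$$
On $\mathcal K_s$ we have $\|\mathcal B_s\|_1+\|\mathcal B_s\|_{6/5}\le C_\sigma$.

**Lemma 5.** *On $\mathcal K_s$, for almost every $x$,*
$$\tau\zeta_s=-N_s-\mathcal B_s+\mathfrak e_s,\qquad|\mathfrak e_s(x)|\le Cg_*(x-X_0)+Cg_*(x-X_s)+o(1)1\{T_x\le s\}+\mathfrak e'_s(x),\tag{5.6}$$
*where $\|\mathfrak e'_s\|_1\le C_\sigma\tau^{-1}\log\tau$ and $\|\mathfrak e'_s\|_{6/5}\le C_\sigma$. On $\mathcal K_\tau$,*
$$\begin{aligned}R={}&\tau\big[F(\ell)-F(\rho)-\langle e^{-\rho},\ell-\rho\rangle\big]+\langle e^{-\ell}-e^{-\rho},N_\tau\rangle+\langle e^{-\ell},\mathcal B_\tau\rangle\\&+M+O(\sigma)+o(1)(1+V_\tau).\end{aligned}\tag{5.7}$$

*Proof.* For $s<T_x$, Itô's formula gives
$$d\big[(\tau-\tilde g(X_s,x))e^{\ell_s(x)}\big]=-e^{\ell_s(x)}\big[\nabla\tilde g(X_s,x)\cdot dB_s+\tau^{-1}\tilde m(X_s,x)\,ds\big].$$
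Integrate up to $s\wedge T_x$ and use (5.4) and (5.5). This proves (5.6) when $|x-X_0|>\varepsilon$. For the remaining $x$ we have $\zeta_s=-1$ and $N_s=\mathcal B_s=0$, while $\tau\le Cg_*(x-X_0)$.

Since $V_\tau=F(\ell)-\langle e^{-\ell},\zeta_\tau\rangle$ and $\|g_*\|_1=\sigma$, it follows that
$$\tau V_\tau=\tau F(\ell)+\langle e^{-\ell},N_\tau+\mathcal B_\tau\rangle+O(\sigma)+o(1)(1+V_\tau).$$
The function $\int_0^\sigma Q_ve^{-\rho}\,dv$ is bounded by $\sigma$, and $\mathcal L$ maps it to $Q_\sigma e^{-\rho}-e^{-\rho}$. Itô's formula for this function and the stochastic Fubini theorem give
$$\langle e^{-\rho},N_\tau\rangle=M+\Lambda-\tau\langle e^{-\rho},\ell-\rho\rangle+O(\sigma).$$
As $F(\rho)=u$, the last two displays yield (5.7). ∎

**5.3.** *The martingale $N$.* Put $\|f\|_\sigma^2=\int(f^2+\sigma|\nabla f|^2)$, and let $\|\cdot\|_{-\sigma}$ be the dual norm on $H^{-1}$.

**Lemma 6.** *For all $z>0$,*
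$$(Q+\nu)\Big(\sup_{s\le\tau}\|N_s\|_{-\sigma}>z\sqrt\tau\Big)\le C_\sigma\exp[-c\sigma^{-1/4}z^2].$$

*Proof.* 1. Let $\mathbf M$ be a continuous Hilbert-valued martingale starting at $0$. Suppose that its final bracket operator $[\mathbf M]$ has trace at most $a_1$ and norm at most $a_2$, where $a_1,a_2$ are deterministic. We claim that
$$Q(\sup\|\mathbf M\|>z)\le\exp\big[a_1/(4a_2)-z^2/(16a_2)\big].\tag{5.8}$$
It suffices to prove this in finite dimensions. Write $e^{\theta\|\mathbf M\|^2}$ as the average of $e^{\sqrt{2\theta}\langle x,\mathbf M\rangle}$ over a standard Gaussian vector $x$. Every real continuous local martingale $M'$ starting at $0$ satisfies
$$E e^{M'}\le\big(Ee^{2[M']}\big)^{1/2}.\tag{5.9}$$
For $\theta=1/(16a_2)$ we therefore get
$$Ee^{\theta\|\mathbf M\|^2}\le\big(E\det(1-8\theta[\mathbf M])^{-1/2}\big)^{1/2}\le e^{4\theta a_1}.$$
Doob's inequality gives (5.8).

2. The function $|z|^{1-d}e^{-|z|/2}$ lies in $L^{6/5}$, and $H^1\subset L^6$. Hölder's inequality and scaling give
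$$(\Gamma*|f|)^2(y)\le C\sigma^{1-d/2}\int e^{-|x-y|/\sqrt\sigma}\,(f^2+\sigma|\nabla f|^2)(x)\,dx .\tag{5.10}$$
The bracket of $\langle f,N\rangle$ has density at most $C1_{\mathcal K_s}(\Gamma*|f|)^2(X_s)$. Over a time interval of length $T$, the bracket operator of $N$ therefore has trace at most $C\sigma^{-1/2}T$.

On $\mathcal K_s$, the lower bound in (5.1) shows that the time spent before $s$ in any cube of side $\sqrt\sigma$ is at most $C\sigma^{d/2}\tau$. Integrating (5.10) along the path, we see that the bracket operator has norm at most $C\sigma\tau$.

3. Let $s_i=(1-2^{-i})\tau$ for $i\ge0$, and let $N^{(i)}$ be the increment process of $N$ on $[s_i,s_{i+1}]$. In (5.8) we may take $a_1=C\sigma^{-1/2}2^{-i}\tau$. Since the norm is bounded by both $a_1$ and $C\sigma\tau$, we may take their geometric mean $a_2=C\sigma^{1/4}2^{-i/2}\tau$.

Put $z_i=2^{-i/8}z/13$, so that $\sum z_i\le z$. The process $N^{(i)}$ is determined by time $\tau-2^{-i-1}\tau$. By Lemma 3(a),
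$$(Q+\nu)\big(\sup\|N^{(i)}\|_{-\sigma}>z_i\sqrt\tau\big)\le C_\sigma2^{i/2}\exp[-c\sigma^{-1/4}2^{i/4}z^2].$$
Summing over $i$ proves the claim for $z\ge1$. For $z<1$ it follows from the bound on the mass of $\nu$. ∎

**5.4.** *The martingale $M$.*

**Lemma 7.** *For all $z>0$,* $\ \nu(|M|>z)\le C\exp[-c\sigma^{-1/4}z]$.

*Proof.* Let $\|\cdot\|_{\psi_2}$ be the sub-Gaussian Orlicz norm under $Q$. The main point is to show that
$$\|D_s\|_{\psi_2}\le C\sigma^{1/4}\tau^{-1/2}\qquad(0\le s\le\tau).\tag{5.11}$$

1. Put $f_v(y,x)=v\,e^{-\rho(x)}\nabla q_v(y,x)$, so that $|f_v|\le C\sqrt v\,p_{2v}(x-y)$. By (5.5) and the bound on $\zeta_s$,
$$D_s=\int_{\sigma/\tau}^\sigma1_{\mathcal K_s}\langle f_v(X_s,\cdot),\zeta_s\rangle\,\frac{dv}v+O\big(\sqrt{\sigma/\tau}\big).\tag{5.12}$$
Both $\zeta_s$ and $\mathcal K_s$ are invariant under time reversal on $[0,s]$. By reversibility, the integrand has the same law as $1_{\mathcal K_s}\langle f_v(X_0,\cdot),\zeta_s\rangle$. In this form the test function is known at time $0$.

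2. Fix $v\in[\sigma/\tau,\sigma]$, and let $f$ be a component of $f_v(X_0,\cdot)$. Then
$$\|f\|_1\le C\sqrt v,\qquad\|f\|_\infty\le C/v,\qquad\||f|*g_*\|_\infty\le C.$$
So (5.6) gives, on $\mathcal K_s$,
$$\tau|\langle f,\zeta_s\rangle|\le|\langle f,N_s\rangle|+C_\sigma\log\tau .\tag{5.13}$$

The bracket of $\langle f,N\rangle$ is at most $\int_0^\tau b_v(X_r-X_0)\,dr$, where
$$b_v(z)=Cv\,(|z|+\sqrt v)^{2-2d}e^{-|z|}.$$
In both dimensions $\|b_v\|_1\le C\sqrt v$. For $d=2$ we have $b_v\le C$, and for $d=3$ we have $\|b_v*G\|_\infty\le C$. By (5.1) and the bound $q_r\le C$ for $r\ge1$, the expected integral of any shift of $b_v$ over a time $v^{-1/2}$ is at most $C$, from any starting point.

Khas'minskii's lemma and the Markov property now give
$$E_Q\exp\Big[c\int_0^\tau b_v(X_r-X_0)\,dr\Big]\le2^{1+\tau\sqrt v}.$$
So the bracket exceeds $C(\tau\sqrt v+x)$ with probability at most $2e^{-x}$. Consequently,
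$$Q(|\langle f,N_s\rangle|>x)\le4\exp\big[-cx^2/(\tau\sqrt v+x)\big].$$

3. On $\mathcal K_s$ the left-hand side of (5.13) is at most $C\tau\sqrt v$. Also $C_\sigma\log\tau\le(\tau\sqrt v)^{1/2}$, because $v\ge\sigma/\tau$. Step 2 therefore gives
$$\|1_{\mathcal K_s}\langle f,\zeta_s\rangle\|_{\psi_2}\le Cv^{1/4}\tau^{-1/2}.$$
Inserting this in (5.12) proves (5.11).

4. Let $M^{(i)}=\int_{s_i}^{s_{i+1}}D_s\cdot dB_s$, with $s_i$ and $z_i$ as in the proof of Lemma 6. Use (5.9), Jensen's inequality in the time variable, and (5.11). This gives
$$E_Q\exp[c\sigma^{-1/4}2^{i/2}|M^{(i)}|]\le C.$$
By Lemma 3(a),
$$\nu(|M^{(i)}|>z_i)\le C2^{i/2}\exp[-c\sigma^{-1/4}2^{3i/8}z].$$
Summing over $i$ proves the claim for $z\ge\sigma^{1/4}$. For smaller $z$ it follows from the bound on the mass of $\nu$. ∎

## 6. Proof of Propositions 3 and 4

**6.1.** *Proof of Proposition 3.*

1. There are $K,\eta_0>0$ such that, for $\psi\in H^1$ orthogonal to $\phi$,
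$$\langle\psi,\mathsf L\psi\rangle+K\langle2\phi\psi,f_0\rangle^2+\tfrac12|\langle2\phi\psi,h\rangle|^2\ge\eta_0\langle\psi,\mathsf H\psi\rangle .\tag{6.1}$$
Suppose not, and take counterexamples with $K=n$, $\eta_0=1/n$ and $\langle\psi_n,\mathsf H\psi_n\rangle=1$. They are bounded in $H^1$, on which the form $\mathsf H-\mathsf L$ is compact. A weak limit $\psi$ is therefore nonzero and orthogonal to $\phi$ and $\phi e^{-\rho}$. It also satisfies $\langle\psi,\mathsf L\psi\rangle+\frac12|\langle2\phi\psi,h\rangle|^2\le0$. This contradicts Proposition 1(iii), since $\langle\partial_i\rho,h_j\rangle=-\delta_{ij}$.

2. On the range of $\Sigma$ put $\Sigma^*(x)=\frac12\langle x,\Sigma^{-1}x\rangle$. Each $x$ in this range has the form $(\xi,\langle\xi,f_0\rangle,\langle\xi,h\rangle)$, where $\xi=2\phi\psi$, $\psi\perp\phi$ and $\Sigma^*(x)=\langle\psi,\mathsf H\psi\rangle$. Indeed, for $x=\Sigma x'$ one takes $\psi=\mathsf G\phi\langle x',\mathbf f\rangle$.

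For such $x$ we have $\xi_\sigma=2\phi e^{-\sigma\mathsf H}\psi$. Hence
$$\|\xi_\sigma\|_\sigma^2\le C\Sigma^*(x),\qquad\|\xi_\sigma-\xi\|_2^2\le C\sigma\Sigma^*(x).$$
Define a bounded quadratic form on $\mathcal H$ by
$$\mathfrak q(\xi,l,\Theta)=(\lambda+\eta)\big[\tfrac12\langle e^{-\rho},\xi_\sigma^2\rangle+\eta\|\xi_\sigma\|_\sigma^2\big]-Kl^2-\tfrac12|\Theta|^2 .$$
By (6.1), we can fix $\eta>0$ such that $\mathfrak q\le(1-\eta_0/2)\Sigma^*$ on the range of $\Sigma$, for all small $\sigma$. By Cauchy–Schwarz, for every $n$ and every $x\in\mathcal H$,
$$\mathfrak q(x)\le(1-\eta_0/4)\Sigma^*(\Pi_nx)+C_\sigma\|(1-\Pi_n)x\|^2 .\tag{6.2}$$

3. For $j<0$ we have $Y\le e^{\lambda(j+1)}w$ under $\nu_j$. So Lemma 3(b) with $f=0$ suffices.

Let $j\ge0$ and suppose that $Y>0$. Then $V_\tau\le1$ and $\|\ell-\rho\|_\infty\le C_\sigma\delta$. If $\delta$ is small in terms of $\sigma$, then $\mathcal K_\tau$ holds. Use (5.7), Taylor's formula and the bound $\|e^{-\ell}-e^{-\rho}\|_\sigma\le C\|\ell-\rho\|_\sigma$. This gives
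$$j\le-R\le\tfrac12\langle e^{-\rho},\xi_\sigma^2\rangle+\eta\|\xi_\sigma\|_\sigma^2+C\|N_\tau\|^2_{-\sigma}/\tau+|M|+C_\sigma .$$

Moreover, $|\Lambda|\le\delta\tau$ and $y_\tau=o(\sqrt\tau)$ imply that $\Lambda^2/\tau\le1+4\delta(j+1)$. Assume $8K\delta\le\eta$, and bound $e^{\lambda j}$ by $e^{-\eta j-(\lambda+\eta)R}$. With (6.2) we obtain
$$Y\le C_\sigma e^{-\eta j/2}\,Y_1Y_2Y_3,$$
where
$$Y_1=w1_{\mathcal G}\,e^{(1-\eta_0/4)\Sigma^*(\Pi_nS)},\qquad Y_2=1_{\mathcal G}\,e^{C_\sigma\|(1-\Pi_n)S\|^2},\qquad Y_3=e^{C\|N_\tau\|_{-\sigma}^2/\tau+C|M|}.$$

4. We choose the parameters in the following order.

- Take $r>1$ as in Lemma 3(b), decreased if necessary so that $r(1-\eta_0/4)<1$. Take $r'<\infty$ such that $1/p:=1/r+2/r'<1$.
- By Lemmas 6 and 7, fix $\sigma$ so small that $Y_3$ is bounded in $L^{r'}(\nu)$.
- By (4.2), fix $n$ so large that $Y_2$ is bounded in $L^{r'}(\nu)$ for all small $\delta$. This uses $\|S\|\le\delta\sqrt\tau$ on $\mathcal G$.

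5. It remains to bound $Y_1$ in $L^r(\nu)$. Let $x\in\mathbb R^n$ be the coordinate vector of $\Pi_nS$, normalised so that $\Sigma^*(\Pi_nS)=|x|^2/2$. On $\mathcal G$ we have $|x|\le C_n\delta\sqrt\tau$.

For $\mathbf a\in\mathbb Z^n$, we can write $\mathbf a\cdot x=\int_0^\tau f(X_s)ds$, with $\tau\mathsf V(f)=|\mathbf a|^2$ and $\|f\|_\infty\le C_n|\mathbf a|/\sqrt\tau$. For small $\delta$, Lemma 3(b) therefore gives
$$\int w^r1_{\mathcal G}\,1\{|x-\mathbf a|_\infty\le1\}\,d\nu\le C_n\exp\big[-\tfrac12|\mathbf a|^2+C_n|\mathbf a|+C_n\delta|\mathbf a|^2\big].$$
Since $r(1-\eta_0/4)<1$, summation over $\mathbf a$ bounds $\int Y_1^r\,d\nu$ once $\delta$ is small enough. Hölder's inequality completes the proof. ∎

**6.2.** *Proof of Proposition 4.* Fix $j$ and an arbitrary $\sigma\in(0,1)$. We discard events of $\nu_j$-measure $o(1)$. These include all events of $Q$-probability $o(\tau^{-1/2})$.

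1. By Lemmas 2, 6 and 7 we may assume that
$$\|S\|\le\log\tau,\qquad\sup_s\|N_s\|_{-\sigma}\le\sqrt\tau\log\tau,\qquad|M|\le\log\tau .$$
Then $\mathcal K_\tau$ holds, and (5.7) gives $V_\tau\le2$. Since $L^{6/5}\subset H^{-1}$, (5.6) gives
$$\sup_{s\le\tau}\|\zeta_s\|_{H^{-1}}\le\tau^{-1/3}.\tag{6.3}$$
By Taylor's formula, (5.7) becomes
$$R=-\tfrac12\langle e^{-\rho},\xi_\sigma^2\rangle-\langle e^{-\rho}\xi_\sigma,N_\tau/\sqrt\tau\rangle+\langle e^{-\rho},\mathcal B_\tau\rangle+M+O(\sigma)+o(1).\tag{6.4}$$

2. Let $N^0=\int_0^\tau\nabla g(X_s,\cdot)\cdot dB_s$, an element of $H^{-1}$. Split $g$ into $\int_0^vq_r\,dr$ and $\int_v^\sigma q_r\,dr$. By (5.1), the gradient of the first part has $L^{6/5}$ norm at most $Cv^{1/4}$. The gradient of the second part has $W^{1,\infty}$ norm at most $Cv^{-3/2}$.

Take $v=\tau^{-1/6}$. As long as $\mathcal K_s$ and the bound (6.3) hold, we get
$$\|\zeta_s\nabla g(X_s,\cdot)\|_{H^{-1}}\le C\tau^{-1/24}.$$
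By (5.5), the integrand of $N_\tau-N^0$ is of the same order. Apply (5.8) to the martingale stopped when one of these conditions fails. We may then assume that $\|N_\tau-N^0\|_{H^{-1}}\le\tau^{11/24}\log\tau$.

Itô's formula, applied to test functions, gives $N^0=\tau(L_\tau-\ell)+g(X_\tau,\cdot)-g(X_0,\cdot)$. Hence
$$\langle e^{-\rho}\xi_\sigma,N_\tau/\sqrt\tau\rangle=\langle e^{-\rho}\xi_\sigma,\xi-\xi_\sigma\rangle+o(1).$$

3. The same splitting shows that $m(y,\cdot)$ can be approximated in $L^1$, uniformly in $y$, by functions that are bounded in $H^1$. So (6.3) allows us to delete $\zeta$ from $\langle e^{-\rho},\mathcal B_\tau\rangle$.

What remains is the time average of a bounded function. By Lemma 2 and reversibility, it converges to
$$\bar m_\sigma=\iint\rho(y)\,m(y,x)\,e^{-\rho(x)}\,dy\,dx=\int\rho e^{-\rho}\Big[\int_\sigma^{2\sigma}q_v(x,x)\,dv-\gamma_\sigma(x)\Big]dx .$$
Thus (6.4) reads
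$$R=\bar m_\sigma-\mathfrak r_\sigma(\xi)+M+O(\sigma)+o(1),\qquad \mathfrak r_\sigma(\xi)=\big\langle e^{-\rho}\xi_\sigma,\ \xi-\tfrac12\xi_\sigma\big\rangle .\tag{6.5}$$
The form $\mathfrak r_\sigma$ is continuous on $H^{-2}$.

4. For the Gaussian field we have $\lambda\mathfrak r_\sigma(\xi_\infty)=\frac12\langle Z,\mathsf K_\sigma Z\rangle$, where
$$\mathsf K_\sigma=\mathsf K-(1-e^{-\sigma\mathsf H})\,\mathsf K\,(1-e^{-\sigma\mathsf H}).$$
This operator is trace class, and it tends to $\mathsf K$ in Hilbert–Schmidt norm as $\sigma\downarrow0$. Its trace is given by
$$\frac{\operatorname{tr}\mathsf K_\sigma}{2\lambda}=\int\rho e^{-\rho}\Big[2\int_\sigma^\infty-\int_{2\sigma}^\infty\Big]\big(q_v(x,x)-\rho(x)\big)\,dv\,dx=\bar m_\sigma+\int\gamma\rho e^{-\rho},$$
where the last step uses (5.3). Therefore
$$-\lambda\big(\bar m_\sigma-\mathfrak r_\sigma(\xi_\infty)\big)=\lambda\int\gamma\rho e^{-\rho}+\tfrac12\big(\langle Z,\mathsf K_\sigma Z\rangle-\operatorname{tr}\mathsf K_\sigma\big).$$
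Under $P_0$, the mean of $\langle Z,\mathsf K_\sigma Z\rangle$ is $\operatorname{tr}\mathsf K_\sigma-\langle\mathbf n,\mathsf K_\sigma\mathbf n\rangle$. Comparison with (2.2) shows that
$$\bar m_\sigma-\mathfrak r_\sigma(\xi_\infty)\to R_\infty\qquad\text{in }L^2(P_0)\text{ as }\sigma\downarrow0.$$

5. For fixed $\sigma$, Lemma 4 gives the joint convergence of $(\Lambda-y_\tau,\,S,\,\bar m_\sigma-\mathfrak r_\sigma(\xi))$. By (6.5) and Lemma 7, the difference between $R$ and the last coordinate tends to zero in $\nu_j$-measure as $\tau\to\infty$ and then $\sigma\downarrow0$. Together with Step 4, this proves the proposition. ∎

## 7. Analysis of the variational problem

We prove Proposition 1. By [4, Theorems 3(ii) and 4(i)], $J$ is strictly decreasing on $(0,1)$ and (1.1) has a minimiser. Moreover, every nonnegative minimiser is strictly positive and, after a shift, radial and strictly decreasing. Let $\phi$ be such a minimiser. The strict monotonicity of $J$ gives $F(\rho)=u$.

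**7.1.** *The Euler–Lagrange equation.*

1. The functions $\phi$ and $\phi e^{-\rho}$ are linearly independent. So the equation in (1.3) holds for some real $\lambda,\mu$, and $\phi$ is smooth and vanishes at infinity. Multiplying the equation by $\phi$ and integrating gives the last identity in (1.3).

A positive eigenfunction is a ground state, so $\mu\le\lambda$. Hence $\lambda\int\rho(1-e^{-\rho})\ge J>0$, which gives $\lambda>0$ and then $\mu>0$. If $\mu=\lambda$, then $\phi$ is positive and superharmonic, which is incompatible with $\phi\in L^2$ for $d\le3$. So $\mu<\lambda$, and $\phi$ decays exponentially. Harnack's inequality and interior elliptic estimates give the bounds on $\nabla\log\phi$.

2. Put $\omega=1-\mu/\lambda\in(0,1)$. The equation reads $\Delta\phi+\mathfrak g(\phi)=0$, with
$$\mathfrak g(x)=2\lambda x(1-\omega-e^{-x^2}).$$
We use the following theorem of Lewin and Rota Nodari [16, Theorem 1], which belongs to the line of work of Kwong, McLeod, and Serrin and Tang.

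> Let $d\ge2$ and $0<x_1<x_2$. Let $\mathfrak g\in C^1[0,x_2]$ vanish at $0,x_1,x_2$, be negative on $(0,x_1)$ and positive on $(x_1,x_2)$, with $\mathfrak g'(0)<0<\mathfrak g'(x_1)$. Suppose that for each $\theta>1$ the function $x\mathfrak g'-\theta\mathfrak g$ has exactly one zero in $(0,x_2)$, and that this zero exceeds $x_1$. Then $\Delta\psi+\mathfrak g(\psi)=0$ has at most one positive radial solution with $\sup\psi<x_2$ and $\psi,\nabla\psi\to0$ at infinity. For this solution, the kernel of $\Delta+\mathfrak g'(\psi)$ in $L^2$ is spanned by the $\partial_i\psi$.

Our $\mathfrak g$ has a single positive zero $x_1$, and
$$\frac{x\mathfrak g'(x)}{\mathfrak g(x)}=1+\frac{2x^2}{(1-\omega)e^{x^2}-1}.$$
This is less than $1$ on $(0,x_1)$. It decreases strictly from $\infty$ to $1$ on $(x_1,\infty)$, as was observed in [11].

Multiply $\mathfrak g$ by $1-(x-x_0)_+^2$, where $x_0$ exceeds $x_1$ and the suprema of the solutions being compared. The hypotheses then hold with $x_2=x_0+1$. So $\phi$ is the only positive radial decaying solution of its equation, and $\ker\mathsf L$ is spanned by the $\partial_i\phi$.

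**7.2.** *Reduction to one constraint.* Put $\mathcal P(\psi)=\int(\Phi(\psi^2)-\omega\psi^2)$. Then $\mathcal P(\phi)=1-u-\omega$, and $\phi$ is a critical point of $\mathcal E-\lambda\mathcal P$. Differentiating along dilations gives $(d-2)J=d\lambda\mathcal P(\phi)$.

*$d=3$:* Here $\mathcal P(\phi)>0$. By Berestycki and Lions [3, Theorem 2], the minimum of $\mathcal E$ subject to $\mathcal P=1$ is attained at a positive radial decaying function, a dilate of which solves $\Delta\psi+\mathfrak g(\psi)=0$. Their hypotheses hold because $\mathfrak g'(0)<0$, $\mathfrak g$ grows linearly, and its primitive is positive for large arguments. By Section 7.1 that dilate is $\phi$. Scaling now gives
$$\mathcal P(\psi)\le\mathcal P(\phi)\,\big(\mathcal E(\psi)/J\big)^3\qquad(\psi\in H^1).\tag{7.1}$$

*$d=2$:* Here $\mathcal P(\phi)=0$, so $\omega=1-u$. Dilations preserve $\mathcal E$ and the sign of $\mathcal P$. Dilating a nonzero $\psi$ to unit $L^2$ norm, we deduce from (1.1) and the strict monotonicity of $J$ that
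$$\mathcal P(\psi)\ge0\ \Longrightarrow\ \mathcal E(\psi)\ge J,\qquad\mathcal P(\psi)>0\ \Longrightarrow\ \mathcal E(\psi)>J.\tag{7.2}$$

In both dimensions, $\phi$ therefore minimises $\mathcal E$ among the nonzero functions with $\mathcal P=\mathcal P(\phi)$.

**7.3.** *Proof of Proposition 1.*

1. A family as in (ii) satisfies $\sum_i\mathcal P(\psi_i)\ge1-u-\omega=\mathcal P(\phi)$. By (7.1) or (7.2), it has a single member $\psi$, and all three inequalities in (ii) are equalities.

So $\psi$ minimises (1.1), and it is radial after a shift. It also minimises $\mathcal E$ subject to $\mathcal P=\mathcal P(\phi)$. Hence it solves $\Delta\psi+\theta\mathfrak g(\psi)=0$ for some $\theta$, and $\theta>0$ by Step 1 of Section 7.1. By uniqueness, $\psi$ is a dilate of $\phi$. Since $\|\psi\|_2=1$, we get $\psi=\phi$. This proves (ii) and completes the proof of (i).

2. The Hessian of $\mathcal E-\lambda\mathcal P$ at $\phi$ is $2\mathsf L$, and $\mathcal P'(\phi)$ is a nonzero multiple of $\Delta\phi$. By Section 7.2, the form $\mathsf L$ is therefore nonnegative on $\{\Delta\phi\}^\perp$. This space contains every $\psi$ as in (iii), because $\Delta\phi=2U\phi$.

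If $\langle\psi,\mathsf L\psi\rangle=0$ for such a $\psi$, then $\mathsf L\psi=\theta\Delta\phi$ for some $\theta$. Differentiating the equation along dilations gives $\mathsf L(x\cdot\nabla\phi)=-\Delta\phi$. Hence $\psi+\theta\,x\cdot\nabla\phi$ lies in $\ker\mathsf L$, which is spanned by the $\partial_i\phi$. Taking the inner product with $\phi$ gives $\theta d/2=0$. So $\psi$ lies in the span of the $\partial_i\phi$, which proves (iii). ∎
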